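# The minimax rate for ranking from pairwise comparisons on every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the minimax entrywise error in the Bradley–Terry–Luce model on every connected comparison graph. It is the expected maximum of the graph's Gaussian free field, capped at one. No assumption is made on the spectral gap, the degrees, or the number of comparisons per pair. The rate is attained by an explicit estimator that can be computed in randomized polynomial time. Whenever uniformly consistent estimation is possible at all, this estimator is also asymptotically normal for every score difference, with the Cramér–Rao variance. The standard estimators do not have these properties. On some graphs the optimal error is $n^{-1/12+o(1)}$, while maximum likelihood and Rank Centrality both have error at least $cn^{1/3}$.

## 1. Introduction

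### 1.1 Setting

There are $n\ge2$ items and $m$ independent comparisons, which form the edges of a fixed connected multigraph $G$. Comparison $e=(a,b)$ is won by $a$ with probability $p_e=\sigma(\theta_a-\theta_b)$. Here $\sigma(x)=1/(1+e^{-x})$ and $\theta\in\mathcal H=\{x\in\mathbb R^n:\sum_i x_i=0\}$. Let $S_i$ be the number of wins of item $i$. The graph Laplacian and the Fisher information are
$$L_G=\sum_{e=(a,b)}(\mathbf e_a-\mathbf e_b)(\mathbf e_a-\mathbf e_b)^\top,\qquad 
A=\operatorname{Cov}(S)=\sum_{e=(a,b)}p_e(1-p_e)(\mathbf e_a-\mathbf e_b)(\mathbf e_a-\mathbf e_b)^\top .$$
Let $\lambda_G$ be the spectral gap of $L_G$, and let $\kappa\ge\max_{i,j}e^{\theta_i-\theta_j}$. Define
$$R_{ij}=(\mathbf e_i-\mathbf e_j)^\top A^+(\mathbf e_i-\mathbf e_j),\qquad R_*=\max_{i,j}R_{ij},\qquad \gamma=\gamma(\theta)=\mathbb E\|Z\|_\infty,\quad Z\sim N(0,A^+).$$
Thus $R_{ij}$ is an effective resistance, and also the Cramér–Rao bound for $\theta_i-\theta_j$. The vector $Z$ is the Gaussian free field. Let $\gamma_G$ be defined like $\gamma$, with $L_G$ in place of $A$. Adding comparisons cannot increase $R_{ij}$, $\gamma$ or $\gamma_G$. We have the elementary bounds
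$$\sqrt{R_*/2\pi}\le\gamma\le\sqrt{2R_*\log 2n},\qquad L_G/(4\kappa)\preceq A\preceq L_G/4,\qquad R_*\le 8\kappa/\lambda_G. \tag{1}$$
For an estimator $\hat\theta$, write $\Delta_{ij}=(\hat\theta_i-\hat\theta_j)-(\theta_i-\theta_j)$. The letters $c,C$ denote positive absolute constants that may change from line to line.

### 1.2 Previous results

For Erdős–Rényi graphs, sharp entrywise rates and normal limits are known (Chen, Fan, Ma and Wang 2019; Chen, Gao and Zhang 2022; Gao, Shen and Zhang 2023). For general graphs, the strongest results I know are the following.

- Hendrickx, Olshevsky and Saligrama (2019, 2020) showed that resistance governs an $\ell_2$-type minimax risk when every edge is compared many times.
- Li, Shrotriya and Rinaldo (2022) gave entrywise upper and lower bounds that nearly match on sufficiently regular graphs.
- Chen (2023) bounded $|\Delta_{ij}|$ for the maximum likelihood estimator (MLE) by a resistance term plus a residual, under a compatibility condition on the graph.
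- Yang and Ma (2026) proved that the MLE and Rank Centrality have entrywise error at most $C\kappa\log^{3/2}n/\sqrt{\lambda_G}$ when $\lambda_G\ge C\kappa^2\log n$. They asked how the error for a given pair depends on the geometry of the design.
- Han, Luo and Xu (2026) proved $|\Delta_{ij}|\lesssim\sqrt{R_{ij}\log n}+\log^2n/\lambda_G$ for the MLE when $\kappa=O(1)$ and $\lambda_G\gg\log^2n$. They proved asymptotic normality when, in addition, $\lambda_G^2R_{ij}\gg\log^4n$.

These results do not determine the optimal error on a general graph, or the graphs on which consistent estimation is possible. This paper settles both questions.

### 1.3 New results

Let $N(s)$ be the number of outcomes of the $m$ comparisons that produce the win vector $s$. Then $\mathbb P_\theta(S=s)\propto N(s)e^{\langle\theta,s\rangle}$. Define the **mode estimator**
$$\hat\theta_i=\frac1{2n}\sum_{j=1}^n\log\frac{N(S-\mathbf e_i+\mathbf e_j)}{N(S+\mathbf e_i-\mathbf e_j)}, \tag{2}$$
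with $\hat\theta=0$ if one of these counts vanishes. The MLE makes the observed $S$ the mean of its fitted distribution. We will see that (2) makes it a local mode.

Let $\xi=A^+(S-\mathbb ES)$. This is the ideal linear error, with covariance $A^+$.

**Theorem 1 (upper bound).** For every $G$, every $\theta\in\mathcal H$ and every $u\ge1$ such that
$$\Gamma:=\gamma+\sqrt{uR_*}\le c,$$
there is an event $\mathcal E$ of probability at least $1-e^{-u}$ for which the mode estimator has the following properties.

(a) On $\mathcal E$,
$$\|\hat\theta-\theta\|_\infty\le C\Gamma,\qquad \|\hat\theta-\theta-\xi\|_\infty\le C\Gamma^{4/3}.$$

(b) For all $i\ne j$ and $\ell\ge1$,
$$\mathbb P\big(\mathcal E,\ |\Delta_{ij}|>C\sqrt{\ell R_{ij}}\big)\le Ce^{-\ell},\qquad 
\mathbb E\big[(\Delta_{ij}-\xi_i+\xi_j)^2;\mathcal E\big]\le C\Gamma^{2/3}R_{ij}.$$

**Theorem 2 (lower bound).** For every $G$, every $\theta^0\in\mathcal H$, every $\rho\in(0,1]$ and every estimator $\tilde\theta$,
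$$\sup_{\theta\in\mathcal H:\ \|\theta-\theta^0\|_\infty\le\rho}\ \mathbb P_\theta\big(\|\tilde\theta-\theta\|_\infty\ge c\min\{\rho,\gamma(\theta^0)\}\big)\ge\tfrac14 .$$

The constants in these theorems do not depend on $\kappa$. On the neighborhood in Theorem 2, $\gamma(\theta)$ is within a factor $e$ of $\gamma(\theta^0)$. So the two theorems match locally at every parameter value.

**Corollary 3 (minimax rate).** Fix $\kappa>1$ and let $\Theta_\kappa=\{\theta\in\mathcal H:\max\theta-\min\theta\le\log\kappa\}$. For every connected $G$,
$$\inf_{\tilde\theta}\sup_{\theta\in\Theta_\kappa}\mathbb E_\theta\|\tilde\theta-\theta\|_\infty\ \asymp_\kappa\ \min\{1,\gamma_G\}\ \asymp\ \min\Big\{1,\sqrt{t_{\rm cov}(G)/m}\Big\},$$
where $t_{\rm cov}(G)$ is the cover time of simple random walk on $G$. In particular, uniformly consistent estimation along a sequence of graphs is possible if and only if $\gamma_G\to0$.

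**Corollary 4 (efficiency).** Along any sequence of instances with $\gamma\to0$, and for any sequence of pairs, the mode estimator satisfies $\Delta_{ij}/\sqrt{R_{ij}}\Rightarrow N(0,1)$. The same holds with $R_{ij}$ evaluated at $\hat\theta$.

**Theorem 5 (the standard estimators fail).** There are instances with $n\to\infty$, $\kappa=4$ and $\gamma=n^{-1/12+o(1)}$ on which, with probability tending to one, the MLE and Rank Centrality both exist and have entrywise error at least $cn^{1/3}$.

**Comparison with earlier bounds.** Take $u$ and $\ell$ of order $\log n$ in Theorem 1. If $R_*\log n\le c$, then with probability at least $1-n^{-10}$ all pairs satisfy
$$|\Delta_{ij}|\le C\sqrt{R_{ij}\log n}\le C\sqrt{\kappa\log n/\lambda_G}.$$
This has no spectral-gap remainder, and it improves on the Yang–Ma rate by a factor $\sqrt\kappa\log n$. When the gap is small, the gain can be polynomial. For example, on a three-dimensional grid with $k$ comparisons per edge, consistency is possible exactly when $k\gg\log n$. The spectral-gap bounds require $k\gg n^{2/3}$.

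**Computation.** The number $N(s)\prod_v s_v!$ is the permanent of an $m\times m$ zero–one matrix. That matrix has a row for each comparison and $s_v$ copies of the incidence column of each item $v$. Jerrum, Sinclair and Vigoda (2004) approximate such permanents to relative error $\varepsilon$ in randomized time polynomial in $m$ and $1/\varepsilon$. Since $R_{ij}\ge4/m$, accuracy $\varepsilon=1/m$ suffices for all the bounds above. I do not claim that this algorithm is practical.

### 1.4 Method

The MLE fails because small biases accumulate across the graph, as in the incidental-parameter problem of Neyman and Scott (1948). A classical remedy is to condition on sufficient statistics for the nuisance parameters (Andersen 1970). Given all win counts other than $S_i$ and $S_j$, the law of $S_i$ depends only on $\theta_i-\theta_j$. Its Fisher information is
$$V_{ij}=\operatorname{Var}\big(S_i\mid S_v,\ v\ne i,j\big).$$
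Our main task is to prove that $V_{ij}\approx1/R_{ij}$, so that conditioning loses almost no information.

We reveal the win counts one at a time and compare each step with a step of Gaussian elimination. Real stable polynomials (Borcea, Brändén and Liggett 2009) provide structure that survives conditioning. Eliminating their variables one at a time follows Gurvits (2008). The martingale view of Laplacian elimination is inspired by Kyng and Sachdeva (2016). Two further devices avoid all logarithmic losses: a quartic modification of effective conductance (Section 3), and an elimination schedule built from generic chaining (Section 4).

## 2. Stable laws

### 2.1 Bernoulli sums

Let $X=k_0+\sum_lX_l$, where $k_0$ is an integer and the $X_l$ are independent Bernoulli$(p_l)$ variables with $0<p_l<1$. Put $q_l=1-p_l$ and $d=\operatorname{Var}X$. Since $|\sigma''|\le\sigma'$, tilting the law by $e^{\lambda X}$ changes its variance by a factor of at most $e^{|\lambda|}$. Hence
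$$\tfrac12\lambda^2d\,e^{-|\lambda|}\le\log\mathbb Ee^{\lambda(X-\mathbb EX)}\le\tfrac12\lambda^2d\,e^{|\lambda|}. \tag{3}$$
The same holds for sums with weights in $[-1,1]$, with $d$ their variance. We call the resulting tail bound Bernstein's inequality.

The mass function $\mu$ of $X$ is log-concave. For $k$ in its support, put
$$\epsilon=\frac{k-\mathbb EX}{d},\qquad \zeta=|\epsilon|+d^{-1/2},\qquad \lambda_k=\log\frac{\mu(k-1)}{\mu(k)},\qquad\tau=\max\{|\lambda_k|,|\lambda_{k+1}|\}.$$
Infinite values are allowed, and we set $\zeta=\infty$ if $d=0$.

**Lemma 6.**

(i) $\mathbb P(X_l=1\mid X=k)$ is nondecreasing in $k$. If $\tau<\infty$, it equals $\sigma(\operatorname{logit}p_l+\lambda)$ for some $\lambda\in[\lambda_k,\lambda_{k+1}]$.

(ii) If $\zeta\le1/2$, then $\tau\le2\zeta$, and $|\lambda-\epsilon|\le5\zeta^2$ for all $\lambda\in[\lambda_k,\lambda_{k+1}]$.

(iii) If $\tau\le1$, then $|\epsilon|\le2\tau+1/d$.

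*Proof.* Let $\mu_l$ be the mass function of $X-X_l$. The conditional odds of $X_l=1$ are $(p_l/q_l)\cdot\mu_l(k-1)/\mu_l(k)$. By log-concavity, the last ratio is nondecreasing in $k$. Since $\mu(k)=p_l\mu_l(k-1)+q_l\mu_l(k)$, it lies between $e^{\lambda_k}$ and $e^{\lambda_{k+1}}$. This proves (i).

Let $M(\lambda)$ be the mean of the tilted law. For finite $\lambda\in[\lambda_k,\lambda_{k+1}]$, the point $k$ is a mode of that law. Every mode of a Bernoulli sum is within $1$ of its mean (Darroch 1964), so $|M(\lambda)-k|\le1$. The bounds on the tilted variance give
$$|M(\lambda)-M(0)|\ge d(1-e^{-|\lambda|}),\qquad |M(\lambda)-M(0)-\lambda d|\le d\lambda^2\quad\text{for }|\lambda|\le1.$$
If $\zeta\le1/2$, the first bound gives $1-e^{-|\lambda|}\le\zeta$, so $|\lambda|\le2\zeta$. Whenever $|\lambda|\le1$, the second gives $|\lambda-\epsilon|\le\lambda^2+1/d$. Parts (ii) and (iii) follow. ∎

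### 2.2 Stability

Let $\mathbb H$ be the open upper half-plane. A real polynomial is *stable* if it does not vanish when all its variables lie in $\mathbb H$. Call a random vector $S$ of nonnegative integers with constant sum *stable* if $P(z)=\mathbb E\prod_az_a^{S_a}$ is stable. The win vector is stable, because its polynomial is $\prod_{e=(a,b)}(p_ez_a+(1-p_e)z_b)$.

Differentiating a stable polynomial, or setting a variable to a real value, gives a stable polynomial or zero (see Wagner 2011). Thus conditioning a stable vector on some coordinates leaves a stable vector on the others. Also, each coordinate has a real-rooted generating polynomial, so it is distributed as a Bernoulli sum.

Call a real rational function *Pick* if it is holomorphic with nonnegative imaginary part when all its variables lie in $\mathbb H$. We use three standard facts.

1. The function $-\partial_aP/P$ is Pick. To see this, factor $P$ in the variable $z_a$.
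2. If $P=\sum_kP_kz_v^k$ and $P_k,P_{k+1}\ne0$, then $-P_{k+1}/P_k$ and $P_k/P_{k+1}$ are Pick. To see this, apply fact 1 to $\partial_v^kP$ and let $z_v\to0$.
3. A univariate Pick rational function has the form $a+bx-\sum_lr_l/(x-x_l)$, with $b,r_l\ge0$ and real $x_l$.

By continuity, facts 1 and 2 persist when some variables are set to $1$.

For a set $W$ and $v\notin W$, let $d_v^W,\epsilon_v^W,\zeta_v^W,\tau_v^W$ be the quantities of Section 2.1 for the law of $S_v$ given $S_W$, evaluated at the realized $S_v$. We write $W+y$ for $W\cup\{y\}$ and $W-y$ for $W\setminus\{y\}$.

**Lemma 7.** Let $S$ be stable, with mass function $\nu$.

(i) For distinct $v,y\notin W$,
$$\tau_v^{W+y}\le\tau_v^W+\tau_y^{W+v},\qquad \tau_v^W\le\tau_v^{W+y}+\tau_y^{W+v}.$$

(ii) If $\nu(s)>0$ and $a,b,c$ are distinct, then
$$\nu(s)\,\nu(s+\mathbf e_a-\mathbf e_c)\ge\nu(s+\mathbf e_a-\mathbf e_b)\,\nu(s+\mathbf e_b-\mathbf e_c).$$

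*Proof.* By conditioning, we may assume $W=\emptyset$. Put $\nu(k,j)=\mathbb P(S_v=k,S_y=j)$ and $Q_k(x)=\sum_j\nu(k,j)x^j$. Represent the law of $S_y$ given $S_v=k$ as a Bernoulli sum $X$.

The function $Q_{k-1}/Q_k$ is Pick and nonnegative on $(0,\infty)$, so it has no pole at $0$. By fact 3,
$$\frac{Q_{k-1}(x)}{Q_k(x)}=\alpha+\beta x+\sum_l\alpha_l\frac{p_lx}{q_l+p_lx},\qquad \alpha,\beta,\alpha_l\ge0 .$$
Multiply by $Q_k$ and compare coefficients:
$$\frac{\nu(k-1,j)}{\nu(k,j)}=\alpha+\beta e^{\lambda_j}+\sum_l\alpha_l\,\mathbb P(X_l=1\mid X=j). \tag{4}$$
By Lemma 6(i), this is within a factor $\exp(\tau_y^{\{v\}})$ of
$$\alpha+\beta+\sum_l\alpha_lp_l=\frac{\mathbb P(S_v=k-1)}{\mathbb P(S_v=k)}.$$
Similarly, $Q_{k+1}/Q_k$ is a Pick function of $1/x$. It therefore equals $\alpha+\beta/x+\sum_l\alpha_lq_l/(q_l+p_lx)$ for some other nonnegative coefficients. The same comparison then holds for $\nu(k+1,j)/\nu(k,j)$. This proves (i).

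For (ii), condition on all coordinates except $a,b,c$, and take $v=c$ and $y=a$. The claim says that (4) is nondecreasing in $j$, which follows from log-concavity and Lemma 6(i). ∎

### 2.3 Reduction to one dimension

For the win vector, put $D_{ab}=\log[N(S)/N(S+\mathbf e_a-\mathbf e_b)]$. Lemma 7(ii) gives the triangle inequality $D_{ac}\le D_{ab}+D_{bc}$. The case $a=c$ follows from log-concavity.

Suppose all $D_{ab}$ are finite. Then $\hat\theta_i=\frac1{2n}\sum_c(D_{ic}-D_{ci})$, so $\hat\theta\in\mathcal H$. The triangle inequality gives $-D_{ji}\le\hat\theta_i-\hat\theta_j\le D_{ij}$. This says that, under $\hat\theta$, the observed $S$ is at least as likely as each $S+\mathbf e_i-\mathbf e_j$. Equivalently,
$$\Delta_{ij}\in J_{ij}:=[\lambda_{S_i},\lambda_{S_i+1}], \tag{5}$$
where the $\lambda_k$ refer to the true law of $S_i$ given $(S_v)_{v\ne i,j}$.

## 3. Conditioning on one coordinate

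In this section $S$ is any stable vector, with mean $\mathbf m$ and covariance $A$. Fix $v$ with $d=A_{vv}>0$, and represent $S_v$ as a Bernoulli sum $X$. Let $\mathbf m^k$ and $A^k$ be the mean and covariance of the other coordinates given $S_v=k$. The quantities $\epsilon$ and $\zeta$ refer to $S_v$. Powers of vectors are taken coordinatewise.

For $a\ne v$, the function $-\mathbb E[S_ax^{S_v}]/\mathbb E[x^{S_v}]$ is Pick and bounded on $(0,\infty)$. So it equals a constant plus $\sum_l\alpha_{la}\,p_lx/(q_l+p_lx)$, with $\alpha_{la}\ge0$. Choose equal coefficients for equal $p_l$. Since $S$ has constant sum, summing over $a$ shows that $\sum_a\alpha_{la}=1$. Comparing coefficients gives
$$\mathbf m_a-\mathbf m_a^k=\sum_l\alpha_{la}\,\mathbb E[X_l-p_l\mid X=k],\qquad c_{va}:=-A_{va}=\sum_l\alpha_{la}p_lq_l\ge0. \tag{6}$$
In particular, the covariance of a stable vector is a weighted graph Laplacian with conductances $c_{ab}$. Its effective conductances are
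$$\mathcal C_{ij}(A)=\min\{h^\top Ah:h_i=1,\ h_j=0\}\le A_{ii}.$$
For a connected Laplacian, $\mathcal C_{ij}=1/R_{ij}$.

On the coordinates other than $v$, let $K$ be the Laplacian with conductances $c_{va}c_{vb}/d$. Let $\bar A$ be the Schur complement of $A$, which has conductances $c_{ab}+c_{va}c_{vb}/d$. Then
$$h^\top Kh=\min_x\sum_ac_{va}(h_a-x)^2,\qquad h^\top\bar Ah=\min_{h_v}h^\top Ah,\qquad K\preceq\bar A.$$
So $\bar A$ has the same effective conductances as $A$. Put $B=A^{S_v}-\bar A$.

**Lemma 8.** There is an absolute constant $C_1\ge1$ such that the following hold.

(i) If $\zeta\le1/2$, then $\pm B\preceq C_1\zeta K$.

(ii) If $0<\epsilon_0\le1/4$ and $d\ge16$, then $\pm\mathbb E[B;|\epsilon|\le\epsilon_0]\preceq C(\epsilon_0)K/d$.

(iii) If $h$ takes values in $[0,1]$, $J=h^\top\bar Ah$ and $0<\eta\le1$, then
$$\mathbb P\big(h^\top A^{S_v}h<(1-\eta)J\big)\le Ce^{-c\eta^2J}.$$

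*Proof. Step 1: increments of the covariance.* The function $g=P_k/P_{k+1}$ is Pick, homogeneous of degree one, and positive on the positive orthant. For a positive vector $w$, the function $t\mapsto g(\mathbf 1+tw)$ is Pick and has only negative poles. Fact 3 gives $w^\top\nabla^2g(\mathbf 1)w\le0$. Since $\nabla^2g(\mathbf 1)\mathbf 1=0$, this holds for every real $w$. Also $\nabla g(\mathbf 1)/g(\mathbf 1)=\mathbf m^k-\mathbf m^{k+1}$. Therefore
$$h^\top(A^k-A^{k+1})h=\frac{d^2}{dt^2}\log g(e^{th})\Big|_{t=0}\le\langle\mathbf m^k-\mathbf m^{k+1},h^2\rangle .$$
The function $1/g(1/z)$ has the same properties and the same logarithmic gradient at $\mathbf 1$. Applying the argument to it bounds the negative of the left side. Hence
$$|h^\top(A^k-A^{k+1})h|\le\langle\mathbf m^k-\mathbf m^{k+1},h^2\rangle. \tag{7}$$

*Step 2: reduction to Bernoulli sums.* The matrices $A^k,\bar A,K$ annihilate constants. So we may shift $h$ to satisfy $\sum_ac_{va}h_a=0$. Then $\omega:=h^\top Kh=\sum_ac_{va}h_a^2$ and $h^\top\bar Ah=\operatorname{Var}\big(\sum_{a\ne v}h_aS_a\big)$. Put
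$$f(k)=h^\top A^kh,\qquad\varphi(k)=\langle h,\mathbf m-\mathbf m^k\rangle,\qquad\chi(k)=\langle h^2,\mathbf m-\mathbf m^k\rangle,$$
and regard these as random variables by setting $k=S_v$. Summing (7) gives $|f(k)-f(k')|\le|\chi(k)-\chi(k')|$. Together with the law of total variance, this gives
$$|f-\mathbb Ef|\le|\chi|+\mathbb E|\chi|,\qquad \mathbb Ef=h^\top\bar Ah-\mathbb E\varphi^2. \tag{8}$$

Set $b_l=\sum_a\alpha_{la}h_a$ and $w_l=\sum_a\alpha_{la}h_a^2\ge b_l^2$. By (6),
$$\varphi=\mathbb E\Big[\sum_lb_l(X_l-p_l)\,\Big|\,X\Big],\qquad \chi=\mathbb E\Big[\sum_lw_l(X_l-p_l)\,\Big|\,X\Big],$$
$$\sum_lb_lp_lq_l=0,\qquad\sum_lw_lp_lq_l=\omega,\qquad \sum_l|b_l|p_lq_l\le\sqrt{d\omega}.$$
If $\zeta\le1/2$, Lemma 6 gives $\mathbb E[X_l-p_l\mid X]=p_lq_l(\epsilon+O(\zeta^2))$. In that case
$$|\varphi|\le C\zeta^2\sqrt{d\omega},\qquad|\chi|\le C\zeta\omega. \tag{9}$$

*Step 3: moments.* Let $d\ge16$ and $\mathcal R=\{|\epsilon|\le\epsilon_0\}$, so that $\zeta\le1/2$ on $\mathcal R$. By Bernstein's inequality, $\mathcal R^c$ has probability at most $Ce^{-cd}$, even after conditioning on any two of the $X_l$. These constants depend on $\epsilon_0$. Apply Jensen's inequality, expand the sums, and use $\mathbb E|X_l-p_l|=2p_lq_l$. This gives
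$$\mathbb E[|\chi|;\mathcal R^c]\le Ce^{-cd}\omega,\qquad\mathbb E[\varphi^2;\mathcal R^c]\le Ce^{-cd}(1+4d)\omega. \tag{10}$$
Take $\epsilon_0=1/4$, and combine (9) and (10) with $\mathbb E\zeta^4\le C/d^2$. We obtain
$$\mathbb E|\chi|\le C\omega/\sqrt d,\qquad\mathbb E\varphi^2\le C\omega/d. \tag{11}$$
These bounds also hold for $d<16$, because $\mathbb E|\chi|\le2\omega$ and $\mathbb E\varphi^2\le\omega$ always.

Part (i) follows from (8), (9) and (11). Part (ii) follows from (8), (10) and (11), using
$$\mathbb E[f-h^\top\bar Ah;\mathcal R]=-\mathbb E[f-\mathbb Ef;\mathcal R^c]-\mathbb P(\mathcal R)\,\mathbb E\varphi^2.$$

For (iii), the shifted $h$ satisfies $|h_a|\le1$. Hence $\omega\le d$ and $\mathbb E\varphi^2\le C$. Also $\chi$ is a conditional expectation of a centered Bernoulli sum with weights in $[0,1]$ and variance at most $\omega\le J$. So $\mathbb E|\chi|\le\sqrt J$. By Jensen's inequality and (3), $\mathbb P(|\chi|>\eta J/2)\le2e^{-c\eta^2J}$. Now (8) proves (iii) when $\eta^2J$ exceeds a large constant, and (iii) is trivial otherwise. ∎

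We next modify the conductance so that elimination produces a gain large enough to offset its own fluctuations. Fix distinct $i,j$ and $0<\eta\le1$. For a symmetric matrix $Q$ with zero row sums, define
$$\Phi_Q(h)=\sum_{a<b}(-Q_{ab})\big[(h_a-h_b)^2+\eta(h_a-h_b)^4\big]=h^\top Qh+\eta\big[4h^\top Qh^3-3(h^2)^\top Qh^2\big]. \tag{12}$$
For a Laplacian $A$, let $F(A)=\min\{\Phi_A(h):h_i=1,\ h_j=0\}$. By clipping, there is a minimizer with values in $[0,1]$. Consequently
$$\mathcal C_{ij}(A)\le F(A)\le(1+\eta)\,\mathcal C_{ij}(A).$$
Fix such a minimizer $h$. For each $v\ne i,j$ of positive variance, let $\omega_v=h^\top Kh$, with $K$ defined at $v$. Since $\omega_v\le\sum_ac_{va}(h_a-h_v)^2$, we have
$$\omega_v\le A_{vv},\qquad\sum_v\omega_v\le2F(A).$$
From now on, fix $\epsilon_0=1/(240C_1)$.

**Lemma 9.** There are absolute constants $c_2,C_2>0$ such that, if $v\ne i,j$, $d=A_{vv}\ge\epsilon_0^{-2}$ and $0<\beta\le c_2\eta$, then
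$$\mathbb E\big[e^{-\beta F(A^{S_v})};\,|\epsilon|\le\epsilon_0\big]\le e^{-\beta F(A)}\big(1+C_2\beta\omega_v/d\big).$$

*Proof.* Write $\omega=\omega_v$. Let $g$ be any $[0,1]$-valued vector on the coordinates other than $v$, with $g_i=1$ and $g_j=0$. Put $x^2=(g-h)^\top K(g-h)$, with $x\ge0$, and extend $g$ by $g_v=\sum_ac_{va}g_a/d$.

For independent copies $U,U'$ of a centered random variable,
$$\tfrac12\mathbb E(U-U')^2=\mathbb EU^2,\qquad\tfrac12\mathbb E(U-U')^4=\mathbb EU^4+3(\mathbb EU^2)^2 .$$
Let $U$ take the value $g_a-g_v$ with probability $c_{va}/d$. The two identities give
$$\Phi_{\bar A}(g)=\Phi_A(g)+3\eta(g^\top Kg)^2/d.$$
Since $h$ is a minimizer and the quartic part of $\Phi_A$ is convex,
$$\Phi_A(g)\ge F(A)+(g-h)^\top A(g-h)\ge F(A)+x^2.$$
Therefore
$$\Phi_{\bar A}(g)\ge F(A)+x^2+3\eta(\sqrt\omega-x)_+^4/d. \tag{13}$$

Now work on $\mathcal R=\{|\epsilon|\le\epsilon_0\}$, where $\delta:=C_1\zeta\le1/120$. Put $\|f\|^2=\sum_ac_{va}f_a^2$. By Lemma 8(i), $|f^\top Bf'|\le\delta\|f\|\|f'\|$ for all $f,f'$.

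The function $\Phi_B$ is invariant under shifts. So center $g$ and $h$ with respect to the weights $c_{va}$. Their values then lie in $[-1,1]$, with $\|h\|=\sqrt\omega$ and $\|g-h\|=x$. For $r=1,2,3$ we have
$$\|h^r\|\le\sqrt\omega,\qquad\|g^r\|\le\sqrt\omega+x,\qquad\|g^r-h^r\|\le rx.$$
The second expression in (12) now gives
$$|\Phi_B(h)|\le8\delta\omega,\qquad|\Phi_B(g)-\Phi_B(h)|\le30\delta x(\sqrt\omega+x)\le x^2/2+900\delta^2\omega. \tag{14}$$
Considering $x\ge\sqrt\omega/2$ and $x<\sqrt\omega/2$ separately, and using $\omega\le d$, we find
$$x^2/2+3\eta(\sqrt\omega-x)_+^4/d\ge\eta\omega^2/(8d).$$
Combine (13) and (14), and minimize over $g$. On $\mathcal R$ this gives
$$F(A^{S_v})-F(A)\ge\frac{\eta\omega^2}{8d}+Y,\qquad Y:=\big(\Phi_B(h)-900\delta^2\omega\big)\mathbf 1_{\mathcal R}.$$

Since $\Phi_B$ is linear in $B$, Lemma 8(ii) and $\mathbb E\delta^2\le C/d$ give $|\mathbb EY|\le C\omega/d$. Also $|Y|\le C\omega\zeta\mathbf 1_{\mathcal R}$. By Bernstein's inequality, $Y$ therefore has sub-Gaussian norm at most $C\omega/\sqrt d$. Hence
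$$\mathbb Ee^{-\beta Y}\le\exp\big(C\beta\omega/d+C\beta^2\omega^2/d\big).$$
For small $c_2$, the gain $\beta\eta\omega^2/(8d)$ absorbs the second term. Since $\beta\omega/d\le1$, the lemma follows. ∎

## 4. Conditioning on all but two coordinates

**Proposition 10.** Let $S$ be any stable vector whose covariance is a connected Laplacian. Define $R_{ij}$, $\gamma$, $\Gamma$ and $V_{ij}$ as in Section 1, and assume $\Gamma\le c$. There is an event $\mathcal G$, determined by $S$, with $\mathbb P(\mathcal G^c)\le4e^{-3u}$, such that for all $i\ne j$ and $C\Gamma^2\le\eta\le1$,
$$\mathbb P\big(\mathcal G,\ V_{ij}<(1-\eta)/R_{ij}\big)\le C\exp(-c\eta^2/R_{ij}).$$

The proof occupies this section. Write $\mathcal C^W_{ab}$ for the effective conductance in $\operatorname{Cov}(S\mid S_W)$. By Lemma 8(i), for distinct $a,b,x\notin W$,
$$\zeta_x^W\le\tfrac12\quad\Longrightarrow\quad(1-C_1\zeta_x^W)\,\mathcal C_{ab}^W\le\mathcal C_{ab}^{W+x}\le(1+C_1\zeta_x^W)\,\mathcal C_{ab}^W. \tag{15}$$

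### 4.1 An elimination schedule

The majorizing measure theorem (Talagrand 2014, Chapter 2) provides successively finer partitions $\mathcal A_0=\{[n]\},\mathcal A_1,\dots$ with $|\mathcal A_k|\le2^{2^k}$ and
$$\sum_k2^{k/2}\operatorname{diam}\mathcal A_k(x)\le C\gamma\quad\text{for every }x.$$
Here $\mathcal A_k(x)$ is the cell containing $x$, and diameters are measured in the metric $\sqrt{R_{ij}}$.

Choose a representative in each cell, so that a representative remains one at all later levels. Let $o$ represent $\mathcal A_0$. Choose $k_0$ with $u\le2^{k_0}<2u$. For $v\ne o$, let $k(v)$ be the first level $k\ge k_0$ at which $v$ is a representative. Define its parent $\pi(v)$ to be $o$ if $k(v)=k_0$, and the representative of $\mathcal A_{k(v)-1}(v)$ otherwise. Put
$$r_v=R_{v,\pi(v)},\qquad\ell_v=4\cdot2^{k(v)}.$$
This defines a tree rooted at $o$. Let $[x,o)$ be the path from $x$ to the root, excluding the root. Levels strictly decrease along this path, and each $v$ on it lies in $\mathcal A_{k(v)}(x)$. Therefore
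$$\sum_{v\ne o}e^{-\ell_v}\le e^{-3u},\qquad\sum_{v\in[x,o)}\sqrt{r_v\ell_v}\le C\Gamma\quad\text{for every }x. \tag{16}$$

Let $a_x=\sum_{v\in[x,o)}r_v\ell_v$ and $T=\max_xa_x\le C\Gamma^2$. Take independent standard exponential variables $E_v$, independent of $S$. Each $v\ne o$ *rings* at time $T-a_v+r_vE_v$, so its hazard rate never exceeds $1/r_v$. Call the clocks *orderly* if $E_v<\ell_v$ for all $v$. In that case every $v\ne o$ rings before time $T$, and its parent has not yet rung when it does.

Let $W_t$ be the set of vertices that have rung by time $t$. For each pair $I=\{i,j\}$, consider the process that reveals $W_t$ and $S_{W_t\setminus I}$. Suppose $v$ rings, and let $W$ be the set of vertices that rang earlier. Call this ring *regular for $I$* if $v\in I$, or if
$$d_v^{W\setminus I}\ge\frac1{4r_v}\quad\text{and}\quad|\epsilon_v^{W\setminus I}|\le\epsilon_0.$$
Say that $I$ is *alive at time $t$* if all rings up to time $t$ are regular for $I$.

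### 4.2 Estimates for one pair

Let $8C_2T\le\eta\le1/6$, and let $A_t=\operatorname{Cov}(S\mid S_{W_t\setminus I})$. For $0\le t\le T$, define
$$\beta_t=c_2\eta\,e^{8C_2(t-T)},\qquad M_t=e^{-\beta_tF(A_t)}\,\mathbf 1\{I\text{ is alive at time }t\}.$$

We claim that $M_t$ is a supermartingale in the filtration of the process for $I$. A ring at $v\in I$ does not change it. A ring at $v\notin I$ whose current variance is below $1/(4r_v)$ sends it to zero. At any other ring, Lemma 9 applies, because $r_v\le\Gamma^2$ is small. The expected multiplicative change is then at most $1+4C_2\beta_tr_v\omega_v$.

Vertex $v$ rings at rate at most $1/r_v$, and $\sum_v\omega_v\le2F(A_t)$. So the jumps contribute drift at most $8C_2\beta_tF(A_t)M_t$. The growth of $\beta_t$ contributes exactly the negative of this amount. This proves the claim.

We have $M_0\le\exp(-c_2\eta(1-\eta)/R_{ij})$. If $I$ is alive and $\mathcal C_{ij}(A_t)<(1-3\eta)/R_{ij}$, then $M_t\ge\exp(-c_2\eta(1-2\eta)/R_{ij})$. The maximal inequality for nonnegative supermartingales gives
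$$\mathbb P\big(\exists t\le T:\ I\text{ is alive and }\mathcal C_{ij}^{W_t\setminus I}<(1-3\eta)/R_{ij}\big)\le e^{-c_2\eta^2/R_{ij}}. \tag{17}$$

For $0<\delta\le1$, call $I$ *$\delta$-good* if, at every $t\le T$ at which it is alive,
$$\mathcal C_{ij}^{W_t\setminus I}\ge\frac1{2R_{ij}},\qquad\zeta_i^{W_t\setminus I}\le\delta,\qquad\zeta_j^{W_t\setminus I}\le\delta.$$
We claim that
$$\mathbb P(I\text{ is not }\delta\text{-good})\le Ce^{-c\delta^2/R_{ij}}. \tag{18}$$

Put $D=1/(2R_{ij})$. We may assume $\delta^2D\ge4$, since otherwise (18) is trivial. The first requirement is covered by (17) with $\eta=1/6$. When it holds, both $S_i$ and $S_j$ have conditional variance at least $D$.

Fix the clocks and $x\in I$. For $k\ge0$, stop the first time that the conditional variance of $S_x$ is at most $2^{k+1}D$. The later conditional means of $S_x$, followed by $S_x$ itself, form a martingale. By (3) and Doob's inequality, this martingale stays within $\delta2^kD/4$ of its starting value, except with probability $2e^{-c\delta^22^kD}$. If it does, then $|\epsilon_x|\le\delta/2$ whenever the conditional variance lies in $[2^kD,2^{k+1}D]$. Sum over $k$ and use $D^{-1/2}\le\delta/2$. This proves (18).

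### 4.3 Good pairs stay alive

A union bound over irregular rings in all the processes would be too costly. Instead we compare the processes along the tree.

Put $\delta_x=C_3\sqrt{r_x\ell_x}$. By (18), for a large absolute constant $C_3$, the pair $\{x,\pi(x)\}$ is $\delta_x$-good except with probability $e^{-\ell_x}$. Let $\mathcal G'$ be the event that this holds for every $x\ne o$ and that the clocks are orderly. By (16), $\mathbb P(\mathcal G'^c)\le2e^{-3u}$.

Put $H(x)=\sum_{y\in[x,o)}\delta_y$ and $\delta_*=\epsilon_0/32$. Since $\Gamma$ is small, all $H(x)$ and all $r_x$ are at most $\delta_*$.

**Claim.** On $\mathcal G'$, every $\delta_*$-good pair is alive at time $T$.

*Proof.* Note that all tree pairs are $\delta_*$-good. We use induction over the rings. Suppose $v$ rings, the earlier rings form the set $W$, and all $\delta_*$-good pairs are alive just before this ring. Since the clocks are orderly, $v,\pi(v)\notin W$. For a vertex $x$, consider the statement
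$$\tau_v^{W-x}\le2\delta_v+4H(x),\qquad\mathcal C_{v,\pi(v)}^{W-x}\ge\frac{e^{-4C_1H(x)}}{2r_v}. \tag{$\mathrm P_x$}$$

*Step A. If $I=\{x,y\}$ is $\delta_*$-good and $(\mathrm P_y)$ holds, then this ring is regular for $I$.*

We may assume $v\notin I$. Put $W'=W\setminus I$. If $x\notin W$, then $W'=W-y$. If $x\in W$, then $W'+x=W-y$, and two applications of Lemma 7(i) give
$$\tau_v^{W'}\le\tau_v^{W'+x}+\tau_x^{W'+v}\le2\tau_v^{W'+x}+\tau_x^{W'}.$$
Goodness gives $\zeta_x^{W'}\le\delta_*$, so $\tau_x^{W'}\le2\delta_*$ by Lemma 6(ii). In both cases, $(\mathrm P_y)$ and (15) now give
$$\tau_v^{W'}\le14\delta_*,\qquad d_v^{W'}\ge\mathcal C_{v,\pi(v)}^{W'}\ge\frac{e^{-4C_1\delta_*}}{2r_v(1+C_1\delta_*)}\ge\frac1{4r_v}.$$
By Lemma 6(iii), $|\epsilon_v^{W'}|\le28\delta_*+4r_v\le\epsilon_0$. So the ring is regular for $I$.

*Step B. The statement $(\mathrm P_x)$ holds for every $x$.*

If $x\notin W$, then $W-x=W$. This is the current conditioning set for the pair $\{v,\pi(v)\}$, and the $\delta_v$-goodness of that pair gives $(\mathrm P_x)$. This case includes the root.

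Now proceed down the tree. Let $x\in W$ and $y=\pi(x)$, and assume $(\mathrm P_y)$. Put $W'=W\setminus\{x,y\}$. Then $W-y=W'+x$, while $W-x$ is either $W'$ or $W'+y$. Since $\zeta_x^{W'},\zeta_y^{W'}\le\delta_x$, (15) gives
$$\mathcal C_{v,\pi(v)}^{W-x}\ge\frac{1-C_1\delta_x}{1+C_1\delta_x}\,\mathcal C_{v,\pi(v)}^{W-y}\ge e^{-4C_1\delta_x}\,\mathcal C_{v,\pi(v)}^{W-y}.$$

It remains to bound $\tau_v^{W-x}$. If $y=v$, then $\tau_v^{W-x}=\tau_y^{W'}\le2\delta_x$. Otherwise, Step A shows that $\{x,y\}$ is still alive after this ring. Its goodness then gives $\tau_x^{W'+v},\tau_y^{W'+v}\le2\delta_x$. Apply Lemma 7(i) to remove $x$ from the conditioning set and, if $y\in W$, again to add $y$. This gives
$$\tau_v^{W-x}\le\tau_v^{W-y}+4\delta_x .$$
Since $H(x)=H(y)+\delta_x$, the statement $(\mathrm P_x)$ follows.

Steps A and B show that this ring is regular for every $\delta_*$-good pair. ∎

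### 4.4 End of the proof of Proposition 10

Fix $I=\{i,j\}$ and $\eta$, and put $W=[n]\setminus\{i,j,o\}$. Combine the Claim, (18) with $\delta=\delta_*$, and (17) with $\eta/6$ in place of $\eta$. This gives
$$\mathbb P\big(\mathcal G',\ \mathcal C_{ij}^W<(1-\eta/2)/R_{ij}\big)\le Ce^{-c\eta^2/R_{ij}}.$$
If $o\in I$, or if $S_o$ is deterministic given $S_W$, then $V_{ij}=\mathcal C_{ij}^W$. Otherwise apply Lemma 8(iii) conditionally on $S_W$, with $v=o$, $(h_i,h_j)=(1,0)$ and parameter $\eta/2$. In that application $J=\mathcal C_{ij}^W$ and $h^\top A^{S_o}h=V_{ij}$. This proves the required bound with $\mathcal G'$ in place of $\mathcal G$.

Finally, set $\mathcal G=\{\mathbb P(\mathcal G'\mid S)\ge1/2\}$. Then $\mathbb P(\mathcal G^c)\le2\mathbb P(\mathcal G'^c)$. Also $\mathbb P(\mathcal G\cap\mathcal D)\le2\mathbb P(\mathcal G'\cap\mathcal D)$ for every event $\mathcal D$ determined by $S$. ∎

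## 5. Proof of Theorem 1

Fix $i\ne j$, and write $R=R_{ij}$ and $V=V_{ij}$. Let $\ell\ge1$ satisfy $\ell R\le c$, and put
$$\eta=C\big(\Gamma^2+(\ell R)^{1/3}\big)\le\tfrac12.$$
We first show that on $\mathcal G$, outside an event of probability $Ce^{-\ell}$,
$$|\xi_i-\xi_j|\le C\sqrt{\ell R},\qquad\sup_{\lambda\in J_{ij}}|\lambda-(\xi_i-\xi_j)|\le C\sqrt{\eta\ell R}. \tag{19}$$

Let $h=A^+(\mathbf e_i-\mathbf e_j)/R$ and $U=\langle h,S-\mathbb ES\rangle=(\xi_i-\xi_j)/R$. By the maximum principle, $|h_a-h_b|\le h_i-h_j=1$ for all $a,b$. So $U$ is a centered sum of the comparison outcomes, with weights in $[-1,1]$ and variance $1/R$. Bernstein's inequality gives the first bound in (19).

Let $\bar U=\mathbb E[U\mid S_v,\ v\ne i,j]$. Then $U-\bar U$ equals $S_i$ minus its conditional mean. Apply the lower bound in (3) conditionally and the upper bound unconditionally:
$$\mathbb E\exp\big(\lambda\bar U+\tfrac12\lambda^2e^{-|\lambda|}V\big)\le\mathbb Ee^{\lambda U}\le\exp\big(\tfrac12\lambda^2e^{|\lambda|}/R\big). \tag{20}$$
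On $\mathcal G$, each of the following holds outside an event of probability $Ce^{-\ell}$.

1. $RV\ge1-\eta$. This is Proposition 10, since $c\eta^2/R\ge\ell$.
2. $RV\le1+C\eta$. Average (20) over $\lambda=\pm\eta$ and use $\cosh\ge1$. Then apply Markov's inequality and $\ell R\le\eta^3$.
3. $R|\bar U|\le3\sqrt{\eta\ell R}$. Take $\lambda=\sqrt{\ell R/\eta}\le\eta$. By (20),
$$\mathbb E[e^{\pm\lambda\bar U};RV\ge1-\eta]\le e^{2\eta\lambda^2/R}=e^{2\ell}.$$
Then apply Markov's inequality.

For the conditional law of $S_i$, these bounds give
$$\epsilon=\frac{U-\bar U}{V}=\frac{\xi_i-\xi_j-R\bar U}{RV}=\xi_i-\xi_j+O\big(\sqrt{\eta\ell R}\big),\qquad\zeta\le C\sqrt{\ell R}\le\tfrac12.$$
Lemma 6(ii) now proves (19).

Let $\mathcal E$ be the event that $\mathcal G$ holds and that (19) holds for every tree pair $\{v,\pi(v)\}$, with $\ell=C\ell_v$. This choice of $\ell$ is allowed because $r_v\ell_v\le C\Gamma^2$. By (16), $\mathbb P(\mathcal E^c)\le5e^{-3u}\le e^{-u}$.

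On $\mathcal E$, the numbers $D_{v,\pi(v)}$ and $D_{\pi(v),v}$ are finite. By the triangle inequality, all $D_{ab}$ are finite, so (5) applies. For tree pairs, $\eta\le C\Gamma^{2/3}$. Sum (19) along paths to the root and use (16). The coordinates of $\hat\theta-\theta$ then lie in an interval of length $C\Gamma$, and those of $\hat\theta-\theta-\xi$ lie in an interval of length $C\Gamma^{4/3}$. Both vectors sum to zero, which proves (a).

For $\ell R\le c$, the tail bound in (b) follows from (5) and (19). For larger $\ell$, it follows from (a). Finally, integrate the second bound in (19) over $\ell\le c/R$, and use (a) for the remaining tail:
$$\mathbb E[(\Delta_{ij}-\xi_i+\xi_j)^2;\mathcal E]\le CR(\Gamma^2+R^{1/3})+Ce^{-c/R}\le C\Gamma^{2/3}R .\qquad∎$$

## 6. The lower bound and the corollaries

We use two Gaussian inequalities.

- **Correlation** (Royen 2014). Symmetric convex sets are nonnegatively correlated under every centered Gaussian measure.
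- **Isoperimetry** (Bakry and Ledoux 1996). Let $\nu\propto e^{-f}$ be a probability measure with $f(x)-\frac12x^\top Qx$ convex, where $Q$ is positive definite. If a set has measure $a$, then its unit neighborhood in the norm $\sqrt{x^\top Qx}$ has measure at least $\Psi(\Psi^{-1}(a)+1)$. Here $\Psi$ is the standard normal distribution function.

*Proof of Theorem 2.* Centering an estimator at most doubles its error, so we work in $\mathcal H$. Let $\mathcal B$ be the unit $\ell_\infty$ ball of $\mathcal H$. Let $Q=MA(\theta^0)$ and $X\sim N(0,Q^+)$, where $M\ge e^2$ is chosen so that
$$g:=\mathbb E\|X\|_\infty=\min\{\gamma(\theta^0)/e,\ \rho/20\}.$$
Put $s=\max_i\sqrt{\operatorname{Var}X_i}\le2g$.

If $\mathbb P(\|X\|_\infty\le t)>1/4$, then one-dimensional anticoncentration gives $s\le Ct$, and Gaussian concentration gives $g\le t+Cs$. So we can fix $r=cg\le g$ such that $\mathbb P(\|X\|_\infty\le\sqrt2\,r)\le1/4$.

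As the prior for $x=\theta-\theta^0$, take the law of $X$ conditioned on $\rho\mathcal B$. By Markov's inequality, it gives mass at most $1/4$ to $\{\|x\|_\infty>\rho/2\}$.

Fix the data. Up to a linear term, the negative log-likelihood is $\sum_{e=(a,b)}\log(1+e^{\theta_a-\theta_b})$. Replace each summand by its tangent lines outside the range $|x_a-x_b|\le2$, and add $\frac12x^\top Qx$ to the total. Call the resulting function $f$, and let $\nu\propto e^{-f}$ on $\mathcal H$. The posterior is $\nu$ conditioned on $\rho\mathcal B$. Since $|\sigma''|\le\sigma'$ and $M\ge e^2$, both
$$f(x)-\tfrac12x^\top Qx\qquad\text{and}\qquad x^\top Qx-f(x)$$
are convex.

Fix $y\in\mathcal H$. The translate of $\nu$ by $-y$ has a log-convex density with respect to $N(0,(2Q)^+)$. The even part of this density is convex, so its sublevel sets are symmetric and convex. Apply the correlation inequality to each sublevel set and $r\mathcal B$, take complements of the sublevel sets, and integrate over the level. This gives
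$$a:=\nu(y+r\mathcal B)\le\mathbb P(\|X\|_\infty\le\sqrt2\,r)\le\tfrac14 .$$
The unit ball of the $Q$-norm lies in $s\mathcal B$. Isoperimetry therefore gives
$$\nu(y+(r+s)\mathcal B)\ge\Psi(\Psi^{-1}(a)+1)\ge2a .$$
The last step holds at $a=1/4$, and it extends to smaller $a$ because $\Psi$ is log-concave.

If $\|y\|_\infty\le\rho/2+r$, then $y+(r+s)\mathcal B\subset\rho\mathcal B$. So $y+r\mathcal B$ has posterior mass at most $1/2$. If $\|y\|_\infty>\rho/2+r$, then $x\in y+r\mathcal B$ forces $\|x\|_\infty>\rho/2$. Take $y=\tilde\theta-\theta^0$ and average over the data. The Bayes probability that the error is at most $r$ is at most $1/2+1/4$. ∎

*Proof of Corollary 3.* By (1), $2\gamma_G\le\gamma(\theta)\le2\sqrt\kappa\,\gamma_G$ on $\Theta_\kappa$. The lower bound is Theorem 2 with $\theta^0=0$ and $\rho=\min\{1,\frac12\log\kappa\}$.

For the upper bound, clip each coordinate of $\hat\theta$ to $[-\log\kappa,\log\kappa]$. This does not increase the error, and it bounds the error by $2\log\kappa$. That suffices unless $\gamma$ is small. For small $\gamma$, Theorem 1 and (1) give
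$$\mathbb P(\|\hat\theta-\theta\|_\infty>C\sqrt u\,\gamma)\le e^{-u}\qquad\text{for }1\le u\le c/\gamma^2.$$
So the risk is at most $C\gamma+2e^{-c/\gamma^2}\log\kappa$.

Finally, Ding, Lee and Peres (2012) proved that $t_{\rm cov}(G)\asymp m(\mathbb E\max_iZ_i)^2$, where $Z\sim N(0,L_G^+)$. Since $Z$ is symmetric and sums to zero, $\mathbb E\max_iZ_i\le\gamma_G\le2\,\mathbb E\max_iZ_i$. ∎

*Proof of Corollary 4.* Take $u=1/\gamma$. Then $\Gamma\to0$ and $\mathbb P(\mathcal E)\to1$. By Theorem 1(b), $\Delta_{ij}=\xi_i-\xi_j+o_{\mathbb P}(\sqrt{R_{ij}})$. The variable $(\xi_i-\xi_j)/\sqrt{R_{ij}}$ has variance one. It is a sum of independent centered terms, each bounded by $\sqrt{R_{ij}}\to0$, so Lindeberg's theorem applies. Evaluating $R_{ij}$ at $\hat\theta$ changes it by a factor of at most $\exp(2\|\hat\theta-\theta\|_\infty)$, which tends to one in probability. ∎

## 7. Proof of Theorem 5

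Rank Centrality uses the Markov chain that moves from $a$ to $b$ at a rate proportional to the number of wins of $b$ over $a$. Its estimate is the centered logarithm of the stationary distribution.

**The instance.** Take hubs $0,1,\dots,k^3$. Join each two consecutive hubs by $k^3$ internally disjoint paths of length three, and call these paths a block. Compare the endpoints of every edge $k$ times. Along each path, from left to right, assign the scores $0,\log2,\log4,0$, and then center them.

We have $n\asymp k^6$ and $\kappa=4$. The series and parallel laws give $R_*\asymp1/k$. By (1), $\gamma=n^{-1/12+o(1)}$.

For one path, let $y_e$ be the fraction of comparisons on its $e$-th edge won by the right endpoint, and put $\bar y_e=1-y_e$. The vector $y$ has mean $p=(\frac23,\frac23,\frac15)$. Its coordinates are independent with variances $v_e/k$, where $v=(\frac29,\frac29,\frac4{25})$. With probability tending to one, every such fraction in the graph lies in $(0,1)$. Both estimators then exist.

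**The estimating equations.** In each block, the estimated score of the right hub minus that of the left hub is the solution $t$ of
$$\sum_{\text{paths in the block}}\psi(y,t)=0,$$
where $\psi$ is as follows.

For the MLE, the likelihood equations say that the residuals form a divergence-free flow. So they are constant along each path and sum to zero across each block. The common residual $\psi$ of a path is determined by
$$\sum_{e=1}^3\operatorname{logit}(y_e-\psi)=t.$$

For Rank Centrality, the stationary net current is constant along each path and sums to zero across each block. Eliminating the two interior vertices shows that, up to a factor common to the block, this current is
$$\psi=\frac{y_1y_2y_3-e^t\,\bar y_1\bar y_2\bar y_3}{y_2y_3+\bar y_1y_3+\bar y_1\bar y_2}.$$

In both cases $\psi$ is strictly decreasing in $t$ and smooth near $(p,0)$. Moreover $\psi(p,0)=0$, and $|\psi|\le1$ for $t\le0$. When taking expectations, set $\psi=0$ if $y\notin(0,1)^3$. For fixed $a>0$, Taylor expansion gives
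$$\mathbb E\,\psi(y,-a/k)=\frac{b-a\,\partial_t\psi(p,0)}k+O(k^{-3/2}),\qquad b=\frac12\sum_ev_e\,\partial_{y_e}^2\psi(p,0). \tag{21}$$

**The bias.** For the MLE, put $\varrho=\sum_e1/v_e=61/4$ and $z=y-p$. The linear part of $\psi(y,0)$ is $\psi_1=\varrho^{-1}\sum_ez_e/v_e$. Its quadratic part is
$$\frac1{2\varrho}\sum_e\frac{2p_e-1}{v_e^2}(z_e-\psi_1)^2.$$
Since $\mathbb E(z_e-\psi_1)^2=(v_e-1/\varrho)/k$, we get
$$b=\frac1{2\varrho}\sum_e\frac{2p_e-1}{v_e}\Big(1-\frac1{\varrho v_e}\Big)=-\frac{12}{61^2}.$$

For Rank Centrality, the numerator and the denominator $D$ are affine in each $y_e$. At $(p,0)$, the numerator vanishes and has partial derivatives $p_1p_2p_3/v_e$. At that point $D=14/45$ and $\sum_e\partial_{y_e}D=2p_2-1$. Thus
$$b=-\frac{p_1p_2p_3(2p_2-1)}{D^2}=-\frac{15}{49}.$$

In both cases $b<0$. Fix $a>0$ so small that (21) is at most $-c/k$ for all large $k$. By Hoeffding's inequality and a union bound, with probability at least $1-k^3e^{-ck}$, every block satisfies $\sum\psi(y,-a/k)<0$. By monotonicity, the estimated difference in every block is then below $-a/k$.

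Summing over the $k^3$ blocks, the estimated difference between the last and first hubs is below $-ak^2$. The true difference is zero. So the entrywise error is at least $ak^2/2\ge cn^{1/3}$. ∎
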